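# Dixmier–Douady theory for finite classifiable C\*-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the weak homotopy types of $\operatorname{Aut}(A)$ and $\operatorname{Aut}(A\otimes\mathcal K)$, and of their classifying spaces, for every unital finite classifiable C\*-algebra $A$. This classifies the locally trivial bundles with these fibres. Without the UCT, we show that KK-theory computes the homotopy type of the space of embeddings into a unital, separable, simple, nuclear, finite, $\mathcal Z$-stable algebra. We also classify the $\mathcal Z$-stable continuous fields of such algebras over any compact metrizable space.

## 1. Introduction

### Previous results

Bundles with fibre $A$ over a CW complex are classified by maps to $B\operatorname{Aut}(A)$. The basic problem of Dixmier–Douady theory is to identify this space.

Thomsen [Th] and Nistor [Ni] computed homotopy groups of $\operatorname{Aut}(A)$ for AF algebras. Dadarlat [D1] did so for all Kirchberg algebras. Dadarlat and Pennig [DP1, DP2, DP3] identified $B\operatorname{Aut}(A\otimes\mathcal K)$ for strongly self-absorbing $A$. Among finite UCT algebras their theory covers $\mathbb C$, $\mathcal Z$ and the UHF algebras of infinite type. For general finite classifiable algebras, embeddings are classified up to approximate unitary equivalence [CGSTW], but this relation does not control homotopy. I recall that work on the homotopy problem has been announced by Gabe and Schafhauser; I know of no written account.

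Without the UCT, Schafhauser [S2] showed that a unital embedding between separable simple nuclear $\mathcal Z$-stable algebras is a limit of isomorphisms if it is invertible on KK-theory and traces. He asked for a compatibility condition that makes KK-theory and traces a complete invariant. In his classification of group actions, Gardella [Ga] introduced such a condition in the KK-theory of a tracial completion. He uses the UCT only to show that it is independent of choices. Both papers concern simple algebras.

### Definitions

Call a C\*-algebra **regular** if it is unital, separable, simple, nuclear, $\mathcal Z$-stable and has a tracial state.

Let $X$ be compact metrizable. A **field** over $X$ is a unital separable nuclear continuous $C(X)$-algebra with nonzero fibres. A field is **regular** if it is $\mathcal Z$-stable and its fibres are regular. We write $KK_X$ for $C(X)$-linear KK-theory.

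Let $\operatorname{Aff}(A)$ be the space of continuous real affine functions on $T(A)$, and let $\rho:K_0(A)\to\operatorname{Aff}(A)$ be the pairing. A **trace map** is a positive linear map $\gamma:\operatorname{Aff}(A)\to\operatorname{Aff}(D)$. It is *faithful* if $\gamma(\hat a)$ is strictly positive for every nonzero $a\ge0$. It is *over $X$* if its dual sends $T(D_x)$ into $T(A_x)$ for all $x$. A homomorphism $\varphi$ induces a trace map $\hat\varphi$.

For a regular field $D$, let $\overline D$ be its uniform tracial completion. Put $D^\sharp=\overline{D\otimes\mathcal Z}$, with inclusion $\iota:D\to D^\sharp$. Every unital trace map $\gamma$ over $X$, from a field $A$ to $D$, is induced by a $C(X)$-linear homomorphism $\theta:A\to\overline D$. We prove, without the UCT, that
$$\langle\gamma\rangle:=[\theta\otimes1]\in KK_X(A,D^\sharp)$$
depends only on $\gamma$ (Proposition 6.1). Call $\kappa\in KK_X(A,D)$ **compatible** with $\gamma$ if $\iota_*\kappa=\langle\gamma\rangle$. When $X$ is a point and $A$ satisfies the UCT, this just says $\gamma\rho=\rho\kappa_*$ (Lemma 6.2).

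Let $\mathbf{KK}(A,B)$ be the KK-theory mapping space, so that $\pi_n\mathbf{KK}(A,B)=KK(A,S^nB)$. Let $\mathbf{KK}_1(A,B)$ be the homotopy fibre of $\mathbf{KK}(A,B)\to\mathbf{KK}(\mathbb C,B)$ over the unit. Its higher homotopy groups are $KK(C_A,S^{n+1}B)$, where $C_A$ is the mapping cone of $\mathbb C\to A$. Write $\operatorname{Emb}$ and $\operatorname{Emb}_1$ for the spaces of embeddings and of unital embeddings, with the point-norm topology.

### New results

**Theorem A (no UCT).** *Let $A$ be unital, separable and nuclear, and let $B$ be regular. The natural maps*
$$\operatorname{Emb}(A,B\otimes\mathcal K)\to\mathbf{KK}(A,B),\qquad \operatorname{Emb}_1(A,B)\to\mathbf{KK}_1(A,B)$$
*are weak equivalences onto unions of components. A component of $\mathbf{KK}_1(A,B)$ occurs if and only if its KK-class is compatible with some faithful unital trace map.*

In particular, two embeddings into $B\otimes\mathcal K$ are homotopic if and only if they have the same KK-class.

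Let $G(A)$ be the group of pairs $(\alpha,\gamma)$, where $\alpha\in\operatorname{Aut}K_0(A)$, $\gamma$ is a linear order automorphism of $\operatorname{Aff}(A)$, and $\gamma\rho=\rho\alpha$. Give it the topology of pointwise convergence. Its subgroup $G_0(A)$, where $\alpha=\mathrm{id}$, is the group of affine homeomorphisms of $T(A)$ that preserve the pairing. We regard all spaces through their singular complexes, so $\operatorname{Aut}K_0(A)$ is discrete. On KK-spaces, the superscript $\times$ selects the components of KK-equivalences.

**Theorem B.** *Let $A$ be regular.*

1. *If $A$ satisfies the UCT, the natural maps of grouplike monoids*
$$\operatorname{Aut}(A\otimes\mathcal K)\to\mathbf{KK}(A,A)^\times\times_{\operatorname{Aut}K_0(A)}G(A),$$
$$\operatorname{Aut}(A)\to\mathbf{KK}_1(A,A)^\times\times_{\operatorname{Aut}K_0(A)}G(A)$$
*are weak equivalences. In particular, for $n\geq1$,*
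$$\pi_n\operatorname{Aut}(A\otimes\mathcal K)\cong KK(A,S^nA)\times\pi_nG_0(A),$$
$$\pi_n\operatorname{Aut}(A)\cong KK(C_A,S^{n+1}A)\times\pi_nG_0(A).$$
2. *If $K_0(A)$ separates traces, then $G_0(A)$ is trivial and both formulas for $\pi_n$ hold without the UCT.*

**Corollary C.** *If $A$ is regular and satisfies the UCT, there is a homotopy pullback*
$$B\operatorname{Aut}(A\otimes\mathcal K)\simeq B\operatorname{Aut}_{KU}(K(A))\times^h_{B\operatorname{Aut}K_0(A)}BG(A).$$
*Thus an $A\otimes\mathcal K$-bundle over a CW complex is the same as a bundle of $KU$-module spectra with fibre $K(A)$, a bundle with fibre $(K_0(A),\operatorname{Aff}(A),\rho)$, and an identification of their local systems of $K_0$-groups.*

Here are three examples.

- For strongly self-absorbing $A$, Theorem B gives the positive components of $GL_1(KU^A)$, as in [DP2].
- For an irrational rotation algebra, $\pi_0\operatorname{Aut}(A)\cong GL_2(\mathbb Z)$ and $\pi_n\operatorname{Aut}(A)\cong\mathbb Z^6$ for all $n\ge1$.
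- If the unit $\mathbb C\to A$ is a KK-equivalence and $T(A)=\operatorname{Prob}(Z)$, then $\operatorname{Aut}(A)\to\operatorname{Homeo}(Z)$ is a weak equivalence.

The last theorem does not assume local triviality.

**Theorem D.** *Let $D$ be a regular field over a compact metrizable space $X$.*

1. *(No UCT.) Let $A$ be a regular field over $X$. A pair $(\kappa,\gamma)$ is induced by a $C(X)$-linear isomorphism $A\to D$ if and only if $\kappa\in KK_X(A,D)$ is invertible, $\kappa_*[1]=[1]$, $\gamma$ is a unital order isomorphism over $X$, and $\kappa$ is compatible with $\gamma$.*
2. *Let $X$ be finite-dimensional and let $A$ be a regular algebra satisfying the UCT. Then $D\cong C(X,A)$ over $X$ if and only if there are $\kappa\in KK(A,D)$ and a trace map $\gamma:\operatorname{Aff}(A)\to\operatorname{Aff}(D)$, both invertible in every fibre, with $\kappa_*[1]=[1]$ and $\gamma\rho=\rho\kappa_*$.*

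When $X$ is a point, the existence of some isomorphism in (1) follows from [Ga]. We do not decide whether compatibility can be weakened to $\gamma\rho=\rho\kappa_*$ without the UCT, which is [S2, Conjecture D]. We do not treat stably projectionless algebras.

### Method

We use the trace-kernel method of [S1, CGSTW] and the reparametrization idea of Kirchberg and Phillips [Ph]. The main tool is a relative existence theorem with exact control of the KK-class (Theorem 4.1). It reduces extension problems for families of embeddings to the tracial completion. There they have explicit solutions, built from a path of projections joining $0$ to $1$ in the hyperfinite II$_1$ factor.

## 2. Quoted results

Homomorphisms between $C(X)$-algebras are $C(X)$-linear unless we are working in ordinary KK-theory. The symbol $\precsim$ denotes Cuntz subequivalence. If $b\precsim e$ and $\delta>0$, there is $z$ with $z^*z=(b-\delta)_+$ and $zz^*$ in the hereditary subalgebra generated by $e$.

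**(Z1)** [TW, DW] A separable unital algebra with approximately central unital copies of $\mathcal Z$ is $\mathcal Z$-stable. If $D$ is separable, unital and $\mathcal Z$-stable, there is an isomorphism $\mu:D\otimes\mathcal Z\to D$ with $\mu(\cdot\otimes1)=\lim_{r\to\infty}\operatorname{Ad}u_r$, for a unitary path with $u_0=1$. Thus $\zeta_r=\operatorname{Ad}u_r^*\circ\mu(1\otimes\cdot)$ is an asymptotically central path of unital embeddings $\mathcal Z\to D$.

**(Z2)** [R, J] A unital $\mathcal Z$-stable algebra has almost unperforated Cuntz semigroup, is $K_1$-injective, and has cancellation of full projections. If it is also exact, $e$ is full, and $d_\tau(b)<d_\tau(e)$ for all tracial states $\tau$, then $b\precsim e$.

For a regular field $D$, put $\|d\|_2=\sup_{\tau\in T(D)}\tau(d^*d)^{1/2}$. The algebra $\overline D$ is obtained by completing bounded sets in this norm. It embeds in $D^\infty=\ell^\infty(D)/\{(d_n):\|d_n\|_2\to0\}$, whose unit ball is also $2$-norm complete. On $\overline D$ we use the traces extended from $D$, and on $D^\infty$ the limit traces.

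**(T)** [CETW, C+] Let $A$ be unital, separable and nuclear.

1. Every unital trace map $\operatorname{Aff}(A)\to\operatorname{Aff}(D)$ is induced by a unital homomorphism $A\to\overline D$.
2. Unital homomorphisms $A\to\overline D$ that agree on traces are approximately unitarily equivalent in $2$-norm. Unital homomorphisms $A\to D^\infty$ that agree on traces are unitarily equivalent.
3. Projections in $M_k(\overline D)$ are subequivalent if $\tau(p)\le\tau(q)$ for all $\tau$, and equivalent if equality holds for all $\tau$.

If the trace map in (T1) is over $X$, the homomorphism is $C(X)$-linear. Indeed, each extreme trace factors through a fibre, and so vanishes on $|\theta(f)-f|^2$ for $f\in C(X)$.

**(K)** Let $A$ be a field. For nonseparable $C$, define $KK_X(A,C)$ as the colimit over separable subalgebras. Let $J$ be a separable stable $C(X)$-algebra.

1. $KK_X(A,-)$ has six-term exact sequences for all extensions [DM, Theorem 5.4]. Also $KK_X(C(X,A_0),C)=KK(A_0,C)$.
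2. Every extension of $A$ by $J$ is $C(X)$-linearly semisplit [Ba]. Its class in $KK_X^1(A,J)$ vanishes if and only if it splits after adding a split extension [Bl, §1.2].
3. Every element of $KK_X(A,J)$ is the class $[\sigma_1,\sigma_0]$ of a Cuntz pair, that is, of two homomorphisms $A\to M(J)$ that agree modulo $J$ [G].
4. Suppose both members of a Cuntz pair absorb every $C(X)$-linear homomorphism $A\to M(J)$, and the class of the pair is zero. Then they are asymptotically unitarily equivalent through unitaries in $1+J$. This is the ideal-related case of [Sz, Theorem C].

**(V)** (Kasparov's Voiculescu theorem; see [DE, §2].) Let $E$ be separable and unital, $J$ separable and stable, and $\lambda,\sigma:E\to M(J)$ unital. Suppose that for every $v\in J$ there are $d_n\in J$ with $d_n^*\lambda(e)d_n\to v^*\sigma(e)v$ for all $e\in E$ and $cd_n\to0$ for all $c\in J$. Then $\lambda$ *absorbs* $\sigma$: there are unitaries $U_n$ such that $U_n(\lambda\oplus\sigma)(e)U_n^*-\lambda(e)$ lies in $J$ and tends to $0$, for all $e$.

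**(M)** [Bu] KK-theory is a stable $\infty$-category that receives a functor from the topologically enriched category of separable C\*-algebras. For a finite complex $Z$ we have $[Z,\mathbf{KK}(A,B)]=KK(A,C(Z,B))$, and a family of homomorphisms is sent to its usual class. On UCT algebras, K-theory is a fully faithful functor to $KU$-modules.

We also use two elementary observations. First, $\mathcal R=\overline{\mathcal Z}$ is the hyperfinite II$_1$ factor, and $D^\sharp$ contains commuting copies of $\overline D$ and $\mathcal R$. We write their products as $m\otimes r$. Fix a Haar unitary $w\in\mathcal R$, and a $2$-norm continuous path of projections $p_s\in\mathcal R$ of trace $s\in[0,1]$. By partitions of unity, $\overline{C(X,B)}$ consists of the bounded $2$-norm continuous functions $X\to\overline B$. The second observation is the following.

**(H)** Let $u$ be a unitary, in a tracial completion or in $D^\infty$, that commutes with a unital copy of $\mathcal R$. Then $uw$ has Haar distribution for every trace. Hence $h=\arg(uw)$ exists as a $2$-norm limit of uniformly bounded continuous functions of $uw$, and $uw=e^{ih}$. Approximating $\arg$ in $L^2(\mathbb T)$ by trigonometric polynomials shows that $\|[h,a]\|_2\to0$ as $\|[uw,a]\|_2\to0$, uniformly in $u$ and in contractions $a$.

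## 3. Lifting with parameters

Let $\Omega$ be $\mathbb N$, $[0,\infty)$, or $\Delta=\{(s,t):s\ge t\ge0\}$. In the first two cases the coordinate is also called $t$. All limits are as $t\to\infty$, uniformly in $s$. For a regular field $D$, put
$$D_\Omega=C_b(\Omega,D)/\{f:\|f(\omega)\|\to0\},\qquad \mathfrak J_\Omega=\{f\in D_\Omega:\|f(\omega)\|_2\to0\}.$$
A *limit trace* is a pointwise limit of a net $f\mapsto\tau_i(f(\omega_i))$, with $\tau_i\in T(D)$ and $t(\omega_i)\to\infty$. It *lies over* $x$ if it restricts to evaluation at $x$ on $C(X)$.

**Lemma 3.1.**

1. *Every separable subset of $D_\Omega$ commutes with a unital copy of $\mathcal Z$. The Cuntz semigroup of $D_\Omega$ is almost unperforated.*
2. *Let $e\in(D_\Omega)_+$ and $g\in C(X)_+$. Suppose $\tau(e)>0$ for every limit trace lying over a point of $\operatorname{supp}g$. Then $gb\precsim e$ for all $b\in(\mathfrak J_\Omega)_+$.*

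*Proof.* (1) Let $f_1,f_2,\ldots\in C_b(\Omega,D)$, and let $(z_j)$ be dense in $\mathcal Z$. On a compact subset of $\Omega$, all sufficiently large $r$ satisfy
$$\|[\zeta_r(z_j),f_i(\omega)]\|\le(1+t(\omega))^{-1}\qquad(i,j\le t(\omega)).$$
Hence this holds everywhere for some continuous function $r=r(\omega)$. Then $z\mapsto(\zeta_{r(\omega)}(z))_\omega$ is the required embedding. By iteration and (Z1), every separable subset lies in a separable $\mathcal Z$-stable subalgebra. Now use (Z2).

(2) Multiplication by $g^{1/2}$ on $D$ factors through $D|_{\operatorname{supp}g}$, so we may assume $g=1$. Represent $e$ and $b$ by functions whose values are positive contractions. By compactness there is $c>0$ such that $\tau(e(\omega))\ge c$ for all extreme $\tau\in T(D)$ and all large $t$. The same then holds for all $\tau\in T(D)$.

Fix $\varepsilon>0$. On some set $\Omega_0=\{t\ge t_0\}$ we have both this bound and $\tau(b(\omega))\le c\varepsilon/10$ for all $\tau$. Let $K\subset\Omega_0$ be compact. In $C(K,D)$ the element $(e-c/2)_+$ is full, and for every tracial state
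$$d_\tau((e-c/2)_+)\ge c/2,\qquad d_\tau((b-\varepsilon)_+)\le c/10.$$
By (Z2), $(b-\varepsilon)_+^{\oplus3}\precsim(e-c/2)_+$. So there is a row $v_K$ over $C(K,D)$ with $\|v_K\|^2\le2/c$ and $v_K^*ev_K=(b-2\varepsilon)_+^{\oplus3}$.

Choose a locally finite partition of unity $(\chi_n)$ on $\Omega_0$, with compact supports $K_n$ and $\chi_n\chi_m=0$ for $|n-m|\ge2$. The rows $v_i=\sum_{n\equiv i\ (2)}\chi_n^{1/2}v_{K_n}$ are bounded and continuous, and
$$v_0^*ev_0+v_1^*ev_1=(b-2\varepsilon)_+^{\oplus3}.$$
Thus $(b-2\varepsilon)_+^{\oplus3}\precsim e^{\oplus2}$. Part (1) gives $(b-2\varepsilon)_+\precsim e$. ∎

The next lemma is a $C(X)$-linear form of the Elliott–Kucerovsky theorem, and follows their use of excision [EK].

**Lemma 3.2.** *Let $0\to J\to E\xrightarrow{q}C\to0$ be a unital extension of separable $C(X)$-algebras, with $C$ a field. Assume:*

**(P)** *If $e\in E_+$, $g\in C(X)_+$ and $q(e)_x\neq0$ for all $x\in\operatorname{supp}g$, then $gb\precsim e$ for all $b\in J_+$.*

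*Then $J$ is stable, and $E\to M(J)$ absorbs $\sigma q$ for every unital $C(X)$-linear $\sigma:C\to M(J)$.*

*Proof.* Let $h\in E$ be a positive contraction with $\|q(h)_x\|=1$ on $\operatorname{supp}g$. Let $j\in J_+$, let $b\in\overline{gJ}$ be a positive contraction, and let $0<\delta<1$. By (P), $b\precsim(h-j-(1-\delta))_+$. Hence there is $z\in J$ with
$$z^*z=(b-\delta)_+,\qquad z^*(1-h+j)z\le\delta.\tag{3.1}$$
Taking $h=g=1$ and $j=b$ gives almost orthogonal equivalent copies of $(b-\delta)_+$. So $J$ is stable by [HR].

Fix $v\in J$ and put $\eta(e)=v^*\sigma(q(e))v$. Fix a finite self-adjoint set $F\subset E$ and $\varepsilon>0$.

*Local approximation.* Let $x\in X$. The map $\eta$ induces a completely positive map $C_x\to J_x$, which is nuclear. Factor it approximately through a matrix algebra. Approximate the map into matrices by a sum of compressions of irreducible representations, and apply Kadison transitivity. This gives finitely many pure states $\omega_m$ of $C_x$, and elements $e_{mi}\in E$ and $b_{mi}\in J$, such that
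$$\eta_m(e)=\sum_{i,k}\omega_m(e_{mi}^*ee_{mk})\,b_{mi}^*b_{mk}$$
satisfies $\|(\eta(e)-\sum_m\eta_m(e))_x\|<\varepsilon$ for $e\in F$. By upper semicontinuity this inequality persists near $x$.

By excision [AAP] there are positive contractions $h_m\in E$ with $\omega_m(h_m)=1$ and $h_mah_m\approx\omega_m(a)h_m^2$, to any prescribed accuracy, for the finitely many elements $a=e_{mi}^*ee_{mk}$. Since $C$ is continuous, a small change by functional calculus arranges $\|q(h_m)_y\|=1$ for all $y$ near $x$. Choose $0\le g\le1$ supported where all these conditions hold, with $g=1$ on a neighbourhood $U_x$ of $x$.

Take $z_m$ from (3.1), with $h=h_m$, with $\delta$ small, and with $b$ almost a unit for the elements $gb_{mi}$. Put $d_m=\sum_ie_{mi}z_mgb_{mi}$. Since $h_mz_m\approx z_m$, we get $d_m^*ed_m\approx g^2\eta_m(e)$ for $e\in F$.

Given finitely many $c\in J$, take $j=\sum_{c,i}e_{mi}^*c^*ce_{mi}$ in (3.1). This makes every $cd_m$ arbitrarily small, without changing $U_x$. Choosing the $d_m$ successively, we can therefore make the cross terms $d_{m'}^*ed_m$ negligible. Their sum $d^x$ satisfies
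$$\|((d^x)^*ed^x-\eta(e))_y\|<2\varepsilon\qquad(y\in U_x,\ e\in F),$$
and can be chosen almost annihilated by any given finite subset of $J$.

*Patching.* Take a partition of unity $(f_x)$ subordinate to finitely many of the $U_x$. Choose the $d^x$ successively with negligible cross terms. Then $d=\sum f_x^{1/2}d^x$ satisfies $\|d^*ed-\eta(e)\|<3\varepsilon$ on $F$. We obtain $d_n\in J$ with $d_n^*ed_n\to\eta(e)$ for all $e\in E$. As $\eta(J)=0$, also $cd_n\to0$ for $c\in J$. Apply (V). ∎

**Proposition 3.3.** *Let $A$ be a field. Let $J\subset\mathfrak J_\Omega$ be an ideal of $D_\Omega$, and let $E\subset D_\Omega$ be a C\*-subalgebra containing $J$ and $C(X)$. Let $\theta:A\to E/J$ be a homomorphism. Suppose that for every $x$, and every limit trace $\tau$ over $x$, the functional $\tau\theta$ on $A_x$ is faithful and has norm less than $1$.*

1. *Every $\xi\in KK_X(A,E)$ that maps to $[\theta]$ is the class of a lift $A\to E$ of $\theta$.*
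2. *If $\Phi$ is a lift, every element of $KK_X(A,J)$ equals $[\Psi,\Phi]$ for some lift $\Psi$.*
3. *Lifts with $[\Psi,\Phi]=0$ are approximately unitarily equivalent through unitaries in $1+J$.*

*Proof.* Put $C=A\oplus C(X)$ and $\theta^+(a,f)=\theta(a)+f(1-\theta(1))$. Each limit trace over $x$ gives a faithful trace on $C_x$. So $\theta^+$ is injective. By Lemma 3.1, the preimage $E'\subset E$ of $\theta^+(C)$ is an extension of $C$ by $J$ that satisfies (P). Here the elements witnessing $gb\precsim e$ can be taken in $J$, by multiplying them with an approximate unit.

Every countable subset of $E'$ lies in a separable subextension $0\to J_0\to E_0\to C\to0$ that satisfies (P). To construct it, repeatedly adjoin witnesses for the relations $(g'-\delta)_+b'\precsim(e'-\delta)_+$ provided by (P), with $\delta$ rational and $e',b',g'$ in countable dense sets. To check (P) in the limit, let $e$ and $g$ be as in (P). Continuity of $C$ gives $\|q(e)_x\|\ge3\delta$ on $\operatorname{supp}g$ for all small $\delta$. If $e',g'$ are within $\delta$ of $e,g$, then (P) applies to $(e'-\delta)_+$ and $(g'-\delta)_+$, and $(e'-\delta)_+\precsim e$. Letting $\delta\to0$ gives (P).

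By Lemma 3.2, $J_0$ is stable. Every homomorphism $A\to M(J_0)$ extends unitally to $C$. So the Busby map $A\to M(J_0)/J_0$ absorbs every split extension, and each of its lifts to $M(J_0)$ is absorbing. These lifts are the same thing as lifts of $\theta$ to $E_0$.

(3) Choose $E_0$ containing both images and so large that the class vanishes in $KK_X(A,J_0)$. Apply (K4).

(2) Choose $E_0\supset\Phi(A)$ such that the given class is $[\sigma_1,\sigma_0]$ over $J_0$. Adding $(\sigma_0\oplus\sigma_1)^{\oplus\infty}$ to both entries puts it in the form $[\operatorname{Ad}v\circ\sigma,\sigma]$ with $v$ unitary. Choose a unitary $U$ such that $\Phi'=\operatorname{Ad}U\circ(\Phi\oplus\sigma)$ agrees with $\Phi$ modulo $J_0$. Put $V=U(1\oplus v)U^*$. Then $\Psi=\operatorname{Ad}V\circ\Phi$ is a lift. By additivity and unitary invariance of Cuntz pairs,
$$[\Psi,\Phi]=[\Phi,\Phi']+[\operatorname{Ad}V\circ\Phi',\Phi']+[\Phi',\Phi]=[\operatorname{Ad}v\circ\sigma,\sigma].$$

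(1) By exactness, $\partial[\theta]=0$ in $KK^1_X(A,J)$. This is the class of the extension pulled back along $\theta$, and it vanishes over some $J_0$ as above. By (K2) and absorption, $\theta$ has a lift $\Phi$. The class $\xi-[\Phi]$ comes from $KK_X(A,J)$. Correct $\Phi$ using (2). ∎

## 4. The relative existence theorem

Let $D$ be a regular field, and let $Y\subset X$ be closed, possibly empty. Put
$$N=\{m\in\overline D:\ m|_Y\in D|_Y\},$$
where $m|_Y$ is the image of $m$ in $\overline{D|_Y}$. Thus $D\subset N\subset\overline D$.

**Theorem 4.1.** *Let $A$ be a field and $\theta:A\to N$ a homomorphism. Suppose that for all $x$ and all $\tau\in T(D_x)$, the functional $\tau\theta$ on $A_x$ is faithful and has norm less than $1$. If $\kappa\in KK_X(A,D)$ maps to $[\theta]\in KK_X(A,N)$, then there is a homomorphism $\varphi:A\to D$ with*
$$[\varphi]=\kappa,\qquad \varphi|_Y=\theta|_Y,\qquad\hat\varphi=\hat\theta.$$

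*Proof.* **Step 1: an asymptotic lift.** Let $E\subset D_{[0,\infty)}$ consist of those $f$ for which $f(t)$ converges in $2$-norm and $f(t)|_Y$ converges in norm. Taking the limit defines $q:E\to N$. Its kernel is an ideal of $D_{[0,\infty)}$ contained in $\mathfrak J_{[0,\infty)}$.

The map $q$ is onto. To see this, let $m\in N$. After subtracting an element of $D$, we may assume $m|_Y=0$. Choose a bounded sequence $d_n\in D$ tending to $m$ in $2$-norm. The function $x\mapsto\|(d_n)_x\|_2$ is upper semicontinuous, by compactness of $T(D)$. So we can cut $d_n$ off to vanish on $Y$, changing it by at most $\|d_n|_Y\|_2+1/n$ in $2$-norm. Linear interpolation now gives a preimage of $m$.

A limit trace $\tau$ restricts on $E$ to $\tau'q$, where $\tau'$ is the extension of $\tau|_D$ to $\overline D$. So Proposition 3.3(1) applies. It gives a lift $\Phi:A\to E$ of $\theta$ whose class is the image of $\kappa$ under the inclusion of constants $D\to E$.

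**Step 2: independence of the parameter.** Define $\alpha,\beta:E\to D_\Delta$ by $\alpha f(s,t)=f(s)$ and $\beta f(s,t)=f(t)$. They agree modulo the ideal
$$J=\{f\in D_\Delta:\ \|f(s,t)\|_2\to0,\ \ \|f(s,t)|_Y\|\to0,\ \ \|f(t,t)\|\to0\}.$$
The pair $(\alpha,\beta)$ therefore induces a homomorphism $KK_X(A,E)\to KK_X(A,J)$, which sends $[\Phi]$ to $[\alpha\Phi,\beta\Phi]$. Since $\alpha=\beta$ on $D$, it kills every class that comes from $D$. Hence $[\alpha\Phi,\beta\Phi]=0$. By Proposition 3.3(3), $\alpha\Phi$ and $\beta\Phi$ are approximately unitarily equivalent through unitaries in $1+J$.

**Step 3: convergence.** Represent each $\Phi(a)$ by a continuous function $\Phi_t(a)$. Take finite sets $F_n$ increasing to a dense subset of $A$. By functional calculus, a unitary in $1+J$ is represented for large $t$ by a unitary-valued function that equals $1$ on the diagonal and over $Y$.

Step 2 thus gives $t_n\nearrow\infty$ and continuous unitary paths $w_n(s)\in D$, for $s\ge t_n$, with $w_n(t_n)=1$, $w_n(s)|_Y=1$ and
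$$\|w_n(s)\Phi_s(a)w_n(s)^*-\Phi_{t_n}(a)\|\le2^{-n}\qquad(a\in F_n,\ s\ge t_n).$$
Define a continuous unitary path by
$$U(s)=w_1(t_2)\cdots w_{n-1}(t_n)\,w_n(s)\qquad(t_n\le s\le t_{n+1}),$$
and $U(s)=1$ for $s\le t_1$. For $a\in F_n$, the function $U(s)\Phi_s(a)U(s)^*$ stays within $2^{-n}$ of its initial value on $[t_n,t_{n+1}]$. So it converges in norm for every $a\in\bigcup_nF_n$.

Thus $\operatorname{Ad}U\circ\Phi$ takes values in the constants, and defines $\varphi:A\to D$. We have $\varphi|_Y=\theta|_Y$ because $U|_Y=1$. We have $\hat\varphi=\hat\theta$ because conjugation preserves traces.

Finally, $[\varphi]$ and $\kappa$ agree in $KK_X(A,D_{[0,\infty)})$. Since $C_0([0,\infty),D)$ is contractible, (K1) identifies this group with $KK_X(A,C_b([0,\infty),D))$. Evaluation at $0$ gives $[\varphi]=\kappa$. ∎

**Corollary 4.2.** *Let $\theta:A\to\overline D$ be unital, with $\tau\theta$ faithful on $A_x$ for all $x$ and all $\tau\in T(D_x)$. Suppose $\kappa\in KK_X(A,D)$ satisfies $\kappa_*[1]=[1]$ and $\iota_*\kappa=[\theta\otimes1]$. Then $(\kappa,\hat\theta)$ is induced by a unital homomorphism $A\to D$.*

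*Proof.* Apply Theorem 4.1 with $Y=\emptyset$ to $(\theta\otimes1)\oplus0$ and the field $M_2(D\otimes\mathcal Z)$. The image of $1$ is a full projection of class $[1]$. By (Z2) it is equivalent to $1\oplus0$. Conjugate into that corner and compose with $\mu$. ∎

## 5. Deforming embeddings to isomorphisms

**Theorem 5.1.** *Let $\varphi:A\to D$ be a unital homomorphism of regular fields that is a $KK_X$-equivalence and is bijective on tracial states. There is a continuous unitary path $(U_t)_{t\ge0}$ in $D$, with $U_0=1$, such that $\operatorname{Ad}U_t\circ\varphi$ converges pointwise to an isomorphism.*

The first two steps adapt the argument of [S2] to fields. The third produces a path instead of a sequence.

*Proof.* Write $i_A:A\to A_{\mathbb N}$ and $i_D:D\to D_{\mathbb N}$ for the constant inclusions, and $q$ for the quotient maps onto $A^\infty$ and $D^\infty$. We apply Proposition 3.3 to unital maps by placing them in the upper left corner of $2\times2$ matrices. Its hypothesis then holds because the fibres are simple. In a sequence algebra, approximate unitary equivalence of maps with separable domain implies unitary equivalence, by a diagonal argument.

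**Step 1: a left inverse.** By (T1) and (T2) there is a unital $\theta:D\to A^\infty$ with $\theta\varphi=qi_A$. This identity makes $\theta$ $C(X)$-linear. The class $(\varphi^*)^{-1}[i_A]$ maps to $[\theta]$, so $\theta\oplus0$ has a lift $\Psi:D\to M_2(A_{\mathbb N})$.

Since $\varphi^*$ is bijective, Proposition 3.3(2) lets us choose $\Psi$ with $[\Psi\varphi,i_A\oplus0]=0$. By part (3), after conjugating $\Psi$ we have $\Psi\varphi=i_A\oplus0$. So $\Psi$ is a unital map into the corner $A_{\mathbb N}$.

**Step 2: comparison with the identity.** Let $\Psi':D\to D_{\mathbb N}$ be $\Psi$ followed by the map induced by $\varphi$. It agrees with $i_D$ on $\varphi(A)$. Traces on $D$ are determined on $\varphi(A)$, so $\Psi'$ and $i_D$ agree on traces. By (T2), $\operatorname{Ad}u\circ q\Psi'=qi_D$ for a unitary $u\in D^\infty$, which commutes with $\varphi(A)$.

Lemma 3.1(1) and $2$-norm completeness give a copy of $\mathcal R$ that commutes with $u$ and with both images. Replacing $u$ by $uw$ and using (H), we may assume $u=e^{ih}$ with $h$ commuting with $\varphi(A)$. Lift $h$ to a self-adjoint $k\in D_{\mathbb N}$. The homotopy $e^{irk}$, $0\le r\le1$, shows that
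$$\varphi^*[\operatorname{Ad}e^{ik}\circ\Psi',\,i_D]=[\operatorname{Ad}e^{ik}\circ i_D\varphi,\,i_D\varphi]=0.$$
As $\varphi^*$ is injective, Proposition 3.3(3) shows that $\Psi'\oplus0$ and $i_D\oplus0$ are unitarily equivalent. The unitary commutes with $1\oplus0$, so we may cut it down to that corner.

Identify $A$ with $\varphi(A)$. We have found a unitary
$$v\in D_{\mathbb N}\cap A'\quad\text{with}\quad v^*Dv\subset A_{\mathbb N}.\tag{5.1}$$

**Step 3: connecting the unitary to $1$.** Represent $v$ by unitaries $v_n$. By (5.1), a sufficiently fast subsequence of $(v_n)$ defines a unitary $y\in D_{\mathbb N}\cap A'$ with $y^*vy\in A_{\mathbb N}$. Then $v'=v(y^*vy)^*$ also satisfies (5.1). It is a commutator, so it is trivial in $K_1(C^*(v,y))$.

Choose a copy of $\mathcal Z$ that commutes with $v$, $y$ and $A$. By $K_1$-injectivity of $C^*(v,y)\otimes\mathcal Z$, the unitary $v'$ is a finite product of exponentials in $D_{\mathbb N}\cap A'$. Lifting the exponents gives the following statement. For finite sets $F\subset A$ and $G\subset D$, and $\varepsilon>0$, there is a unitary path $(u(r))_{0\le r\le1}$ in $D$ with $u(0)=1$ and
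$$\|[u(r),a]\|<\varepsilon\quad(a\in F,\ 0\le r\le1),\qquad \operatorname{dist}(u(1)^*du(1),A)<\varepsilon\quad(d\in G).$$

**Step 4: intertwining.** Take dense sequences $(a_i)$ in $A$ and $(d_i)$ in $D$. Choose such paths $u_n$, and elements $a_{i,n}\in A$, inductively. With $U_{n-1+r}=u_1(1)\cdots u_{n-1}(1)u_n(r)$, we require
$$\|U_n^*d_iU_n-a_{i,n}\|<2^{-n}\qquad(i\le n).$$
We also require that $u_n(r)$ commutes to within $2^{-n}$ with $a_1,\dots,a_n$ and with all $a_{i,m}$ for $m<n$. Then $\operatorname{Ad}U_t|_A$ converges pointwise to an embedding $\psi$. Since $\|d_i-\psi(a_{i,n})\|\le2^{1-n}$, the map $\psi$ is onto. ∎

**Remark 5.2.** It suffices to check bijectivity on traces in each fibre. The extreme traces of a field are exactly the extreme traces of its fibres. So $T(\varphi)$ is then a continuous bijection between the extreme boundaries, and hence a Borel isomorphism of these Polish spaces. Both trace spaces are metrizable Choquet simplices, so $T(\varphi)$ is bijective.

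## 6. The class of a trace map, and Theorem D

**Proposition 6.1.** *Let $A$ be a field and $D$ a regular field. If two unital homomorphisms $\theta_0,\theta_1:A\to\overline D$ agree on traces, then $[\theta_0\otimes1]=[\theta_1\otimes1]$ in $KK_X(A,D^\sharp)$.*

*Proof.* We use an Eilenberg swindle with summable traces. Since $\mathcal Z\otimes\mathcal Z\cong\mathcal Z$, it suffices to prove the equality in $M=\overline{D\otimes\mathcal Z\otimes\mathcal Z}\supset D^\sharp$.

In the last copy of $\mathcal R$, choose decreasing projections $e_n$ of trace $2^{-n}$, for $n\ge1$. Choose also partial isometries $s_n$ with $s_n^*s_n=e_n$ and orthogonal ranges. Let $I$ be the closed ideal of $\ell^\infty(M)$ generated by $e=(e_n)$. The full corner $eIe\subset I$ induces an isomorphism on $KK_X(A,-)$. The shift $S(m_n)=(m_{n+1})$ preserves both algebras.

The $2$-norm convergent sum $\Sigma(m)=\sum_ns_nm_ns_n^*$ defines a homomorphism $eIe\to M$. It is Murray–von Neumann equivalent to $\mathrm{ev}_1\oplus\Sigma S$. Therefore
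$$\xi\in KK_X(A,I),\quad S_*\xi=\xi\quad\Longrightarrow\quad(\mathrm{ev}_1)_*\xi=0.\tag{6.1}$$

Next we show that $I$ contains every sequence of contractions $x_n\in D^\sharp$ with $\|x_n\|_2=O(2^{-n})$. Put $m_n=x_n^*x_n$ and $f(\lambda)=\min(1,\lambda/\varepsilon)$. Functional calculus of $m_n$, together with the last copy of $\mathcal Z$, gives a homomorphism $\overline{C([0,1],\mathcal Z)}\to M$. Let $P_n$ be the image of the projection $\lambda\mapsto p_{f(\lambda)}$. Then
$$\|m_n-P_nm_n\|\le\varepsilon,\qquad \sup_\tau\tau(P_n)=\sup_\tau\tau(f(m_n))=O(4^{-n}).$$
By (T3), $P_n$ is subequivalent to $e_n$ for large $n$. Each $e_n$ is full in $M$, so $(P_n)\in I$. Letting $\varepsilon\to0$ gives $(x_n)\in I$.

By (T2), choose unitaries $u_n\in\overline D$ such that $\Theta_n=\operatorname{Ad}u_n\circ\theta_0$ tends to $\theta_1$ pointwise in $2$-norm. By (H), write $u_{n+1}u_n^*\otimes w=e^{ih_n}$ in $D^\sharp$, with $\|h_n\|\le\pi$. We choose the convergence so fast that, for $a$ in a countable dense set, both $\|\Theta_n(a)-\theta_1(a)\|_2$ and $\|[h_n,\Theta_n(a)]\|_2$ are $O(2^{-n})$. This is possible by the uniformity in (H).

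Then $\xi=[(\Theta_n)_n,(\theta_1)_n]$ is a class in $KK_X(A,I)$. Conjugating the first entry by $(e^{irh_n})_n$, for $0\le r\le1$, is a homotopy of Cuntz pairs from $\xi$ to $S_*\xi$. By (6.1), $[\theta_0]-[\theta_1]=(\mathrm{ev}_1)_*\xi=0$ in $KK_X(A,M)$. ∎

**Lemma 6.2.** *Let $A$ be unital, separable and nuclear, and satisfy the UCT. Let $D$ be a regular field, $\kappa\in KK(A,D)$, and $\theta:A\to\overline D$ a homomorphism. Then $\iota_*\kappa=[\theta\otimes1]$ if and only if $\hat\theta\rho=\rho\kappa_*$.*

*Proof.* Necessity is clear. Conversely, let $z\in KK(A,\overline D)$ be the difference of $[\theta]$ and the image of $\kappa$. By (T3), $z$ induces zero on $K_0$. The map $K_1(\overline D)\to K_1(D^\sharp)$ is zero, because $u\otimes1$ is homotopic to $u\otimes w$, which is an exponential by (H). So the image of $z$ in $KK(A,D^\sharp)$ induces zero on K-theory.

The universal UHF algebra $\mathcal Q$ embeds in $\mathcal R$. Hence $D^\sharp\to\overline{D\otimes\mathcal Z\otimes\mathcal Z}$ factors through $D^\sharp\otimes\mathcal Q$, whose K-theory is divisible. By the UCT, $z$ vanishes there. Now use $\mathcal Z\otimes\mathcal Z\cong\mathcal Z$. ∎

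**Proof of Theorem D.** The conditions are clearly necessary.

For (1), Corollary 4.2 realizes $(\kappa,\gamma)$ by a unital homomorphism. Theorem 5.1 deforms it to an isomorphism. The deformation is a homotopy that preserves traces, so it preserves $(\kappa,\gamma)$.

For (2), use (T1), Lemma 6.2 and Corollary 4.2 to obtain a unital homomorphism $C(X,A)\to D$ that induces $\kappa$ and $\gamma$. Over a finite-dimensional base, a fibrewise KK-equivalence of nuclear continuous fields is a $KK_X$-equivalence [D2]. Apply Remark 5.2 and Theorem 5.1. ∎

## 7. Spaces of embeddings

Let $A$ be unital, separable and nuclear, and let $B$ be regular. Put $H=\operatorname{colim}_k\operatorname{Emb}(A,M_k(B))$.

Nearby projections are conjugate by unitaries that depend continuously on them. So evaluation at $1$ makes $H$ and $\operatorname{Emb}(A,B\otimes\mathcal K)$ fibrations over the nonzero projections in $\bigcup_kM_k(B)$ and in $B\otimes\mathcal K$, respectively. These bases are weakly equivalent and the fibres agree. Hence $H\simeq\operatorname{Emb}(A,B\otimes\mathcal K)$. The same holds for subspaces defined by conditions on KK-classes and trace maps.

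We use two conventions when applying Theorem 4.1, always with domain the field $C(X,A)$. First, we replace $B$ by a large matrix algebra over it, so that the given maps land in $B$ or its completion and the image of $1$ has trace less than $1$. Second, we construct maps into $B\otimes\mathcal Z$ and return to $B$ using $\mu$. By (Z1) this changes the boundary values only by a homotopy with constant trace maps, which we insert in a collar.

**Lemma 7.1 (spheres).** *Let $\varphi\in H$ and $n\geq1$. Every $y\in KK(A,S^nB)$ is represented by an $n$-sphere in $H$, based at $\varphi$, along which the trace map is constant.*

*Proof.* Let $X$ be the one-point compactification of $(0,1)^n$. Take $Y=\{\infty\}$ and $D=C(X,B\otimes\mathcal Z)$. We claim that the inclusion $S^nB\to N$ is null-homotopic.

Write $S^nB=C_0(\mathbb T\setminus\{1\})\otimes S^{n-1}B$. For $0\le r\le1$, send $g\otimes b$ to the function
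$$(s,x')\longmapsto b(x')\otimes g\big(e^{2\pi ir(s-p_s)}\big).$$
This function is $2$-norm continuous. It vanishes at infinity, because $s-p_s=0$ at $s=0$ and at $s=1$. We obtain a point-norm continuous path of homomorphisms into $N$. It is zero at $r=0$. At $r=1$ it is the inclusion, since $e^{2\pi ip_s}=1$. This proves the claim.

So $\kappa=([\varphi]+y)\otimes1$ maps to the class of the constant homomorphism $\theta=\varphi\otimes1$ in $KK(A,N)$. Apply Theorem 4.1. ∎

**Lemma 7.2 (discs).** *Let $X$ be the closed $n$-disc, $n\ge1$, let $Y$ be its boundary, and let $\kappa\in KK(A,B)$. Let*
$$\varphi:A\to C(Y,B),\qquad\theta:A\to\overline{C(X,B)}$$
*be homomorphisms with faithful trace maps at every point. Suppose that the class of each is the image of $\kappa$ under the inclusion of constants. Put $f(r)=\max(0,2r-1)$. Then $\varphi$ extends to a map $X\to H$ whose trace map at $ry$, for $y\in Y$, is*
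$$f(r)\hat\varphi_y+(1-f(r))\hat\theta_{ry},$$
*up to the insertion of a collar.*

*Proof.* Take $D=C(X,B\otimes\mathcal Z)$. Define a homomorphism
$$\Lambda:C(Y,B)\oplus\overline{C(X,B)}\to N,$$
$$\Lambda(b,m)(ry)=b(y)\otimes p_{f(r)}+m(ry)\otimes(1-p_{f(r)}).$$
It takes values in $N$ because $\Lambda(b,m)|_Y=b\otimes1$. For a constant $b\in B$ we have $\Lambda(b,b)=b\otimes1$.

By hypothesis, the class of $(\varphi,\theta)$ is the image of $\kappa$ under $b\mapsto(b,b)$. Hence the class of $\Lambda\circ(\varphi,\theta)$ in $KK(A,N)$ is the image of the constant class $\kappa\otimes1\in KK(A,D)$. Apply Theorem 4.1. ∎

**Proof of Theorem A.** Lemma 7.1 shows that $H\to\mathbf{KK}(A,B)$ is onto on $\pi_n$, for $n\ge1$ and every base point.

Suppose $\varphi:S^{n-1}\to H$, with $n\ge1$, becomes null-homotopic in $\mathbf{KK}(A,B)$. Its class is then that of the constant family $\varphi_{y_0}$, for any point $y_0$. Lemma 7.2, with $\theta$ constantly equal to $\varphi_{y_0}$, extends $\varphi$ over the disc. This proves injectivity on all homotopy groups and on $\pi_0$, and so the first assertion.

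The space $\operatorname{Emb}_1(A,B)$ is a fibre of the fibration $\operatorname{Emb}(A,B\otimes\mathcal K)\to\operatorname{Emb}(\mathbb C,B\otimes\mathcal K)$. Apply the first assertion to both $A$ and $\mathbb C$. It identifies $\operatorname{Emb}_1(A,B)$ with the union of those components of $\mathbf{KK}_1(A,B)$ whose KK-class is represented by an embedding. By cancellation, that embedding can be taken unital. A unital embedding $\varphi$ is compatible with the faithful trace map $\hat\varphi$. The converse is Corollary 4.2. ∎

Under the UCT we can also prescribe the traces. Let $L$ be the space of pairs $(\alpha,\gamma)$, where $\alpha:K_0(A)\to K_0(B)$ is a homomorphism, $\gamma$ is a faithful trace map, and $\gamma\rho=\rho\alpha$. For a subspace $L'\subset L$, let $H_{L'}\subset H$ be its preimage.

**Proposition 7.3.** *If $A$ satisfies the UCT, then for every subspace $L'\subset L$ the map*
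$$H_{L'}\to\mathbf{KK}(A,B)\times_{\operatorname{Hom}(K_0(A),K_0(B))}L'$$
*is a weak equivalence.*

*Proof.* Let $X$ be the $n$-disc, $n\ge0$, with boundary $Y$. Suppose we are given $\varphi:Y\to H_{L'}$ and an extension over $X$ of its image in the target. We must lift this extension, up to homotopy relative to $Y$.

The extension determines a class $\kappa\in KK(A,B)$ and a continuous family $(\kappa_*,\gamma_x)\in L'$. For $n\geq1$, after a homotopy relative to $Y$, we may assume $\gamma_{ry}=\hat\varphi_y$ for $r\ge1/2$.

The class $\kappa_*[1]$ is strictly positive on traces. By (Z2) it is the class of a projection $p\in M_k(B)$. The family $(\gamma_x)$ is a unital trace map from $A$ to the field $C(X,pM_k(B)p)$. Realize it using (T1), tensor with $1_{\mathcal Z}$, and compose with the extension of $\mu$ to tracial completions. By Lemma 6.2, this gives
$$\theta:A\to\overline{C(X,M_k(B))}$$
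with trace maps $\gamma_x$, whose class is the image of $\kappa$.

For $n=0$, Theorem 4.1 now gives the lift. For $n\ge1$, Lemma 7.2 extends $\varphi$ with trace maps $\gamma_x$, up to a collar. In $\mathbf{KK}(A,B)$, this extension differs from the prescribed one by an element of $KK(A,S^nB)$. Correct it by attaching a sphere from Lemma 7.1. That sphere is constant in $L'$, so the corrected map is the required lift. ∎

## 8. Automorphism groups and bundles

For regular $A$ and $B$, let $\operatorname{Emb}^\times$ and $\operatorname{Emb}_1^\times$ denote the subspaces of embeddings that are KK-equivalences and induce order isomorphisms on $\operatorname{Aff}$.

**Lemma 8.1 (no UCT).** *The inclusion $\operatorname{Iso}(A,B)\to\operatorname{Emb}_1^\times(A,B)$ is a weak equivalence. So is the map $\operatorname{Aut}(A\otimes\mathcal K)\to\operatorname{Emb}^\times(A,A\otimes\mathcal K)$ given by restriction to $A\otimes e_{11}$.*

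*Proof.* A map from a disc $X$ to $\operatorname{Emb}_1^\times(A,B)$ gives a homomorphism $\varphi:C(X,A)\to C(X,B)$. It is a $KK_X$-equivalence, because it is homotopic to a constant family. It is bijective on traces by Remark 5.2.

Theorem 5.1 deforms $\varphi$ to a family of isomorphisms. Each $\varphi_x$ that is already an isomorphism remains one throughout the deformation, including at its endpoint. So all relative homotopy sets are trivial, which proves the first assertion.

The second map is a map of fibrations over the nonzero projections $p\in A\otimes\mathcal K$. The fibre of its target is $\operatorname{Emb}^\times_1(A,p(A\otimes\mathcal K)p)$. If this is nonempty, it contains an isomorphism by the first assertion. By Brown's stable isomorphism theorem, that isomorphism extends to an automorphism of $A\otimes\mathcal K$. Translating by it, we need only compare the fibres over $p=1\otimes e_{11}$.

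The stabilizer of this $p$ maps onto $\operatorname{Aut}(A)$, with continuous section $\beta\mapsto\beta\otimes\mathrm{id}$. An element $\beta$ of the kernel is $\operatorname{Ad}u$ for a unique multiplier unitary with $up=p$, namely
$$u=\sum_i\beta(1\otimes e_{i1})(1\otimes e_{1i}).$$
So the kernel is the unitary group of $M((1-p)(A\otimes\mathcal K)(1-p))$, in the strict topology. This group is contractible, because the algebra is stable. Hence the stabilizer is equivalent to $\operatorname{Aut}(A)$, and the first assertion completes the proof. ∎

**Proof of Theorem B.** (1) Apply Proposition 7.3 with $B=A$ and $L'=G(A)$, and restrict to the components of KK-equivalences. This gives
$$\operatorname{Emb}^\times(A,A\otimes\mathcal K)\simeq\mathbf{KK}(A,A)^\times\times_{\operatorname{Aut}K_0(A)}G(A).$$
Take homotopy fibres over the unit in $\mathbf{KK}(\mathbb C,A)$. By Theorem A with domain $\mathbb C$, we get
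$$\operatorname{Emb}^\times_1(A,A)\simeq\mathbf{KK}_1(A,A)^\times\times_{\operatorname{Aut}K_0(A)}G(A).$$
Lemma 8.1 identifies the left sides with the two automorphism groups. The maps respect composition by the functoriality in (M).

(2) If $K_0(A)$ separates traces, the trace map of an embedding of $A$ is determined by its map on $K_0$. It is therefore constant along paths. So $\operatorname{Emb}^\times$ and $\operatorname{Emb}_1^\times$ are unions of path components of $\operatorname{Emb}$ and $\operatorname{Emb}_1$. Apply Theorem A and Lemma 8.1. ∎

**Proof of Corollary C.** By (M), $\mathbf{KK}(A,A)^\times\simeq\operatorname{Aut}_{KU}(K(A))$. By the UCT, its group of components maps onto $\operatorname{Aut}K_0(A)$. The homotopy pullback in the statement is therefore connected. By Theorem B, the natural map to it from $B\operatorname{Aut}(A\otimes\mathcal K)$ is a weak equivalence on loop spaces, and so is a weak equivalence. ∎
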